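\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\usepackage{fullpage}

\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{conjecture}[definition]{Conjecture}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{proposition}[definition]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\newtheorem{example}[definition]{Example}

\DeclareMathOperator{\edim}{edim}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rg}{rg}
\def\C{\mathbb{C}}
\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\proj{\mathbb{P}}
\def\sys{\mathcal{L}}

\begin{document}

\title{Nagata's inequality for linear systems in $\mathbb P^2$\\
with arbitrarily many different multiplicities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
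Suppose that a plane curve of degree $d$ has multiplicities $m_1,\dots,m_r$ at
very general points, and that each value occurs at least $16$ times among the
$m_i$. We prove that $d^2\geq\sum m_i^2$, as the Hirschowitz--Harbourne
Conjecture predicts. The number of values, their sizes and their ratios are
arbitrary. We also disprove the conjecture of Dumnicki and Jarnicki that
non-special systems always admit a reduction algorithm.
\end{abstract}

\maketitle

\section{Introduction}

The ground field is $\C$, and $\N=\{0,1,2,\dots\}$.

\begin{definition}
For a finite set $D\subset\Z^2$ let $V_D$ be the span of the monomials
$X^iY^j$, $(i,j)\in D$. Given $m_1,\dots,m_r\in\N$, the \textit{system}
$\sys_D(m_1,\dots,m_r)$ is the projectivization of the space of those
$f\in V_D$ which have multiplicity at least $m_i$ at $p_i$, for general
$p_1,\dots,p_r\in(\C^*)^2$. For $D=\{(i,j)\in\N^2\mid i+j\leq d\}$ we write
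$\sys_d(m_1,\dots,m_r)$.
\end{definition}

\begin{remark}\label{open}
A system is empty exactly when the matrix of its conditions, with columns
indexed by $D$, has independent columns. The minors of this matrix are Laurent
polynomials in the coordinates of the points, so emptiness may be checked on a
single configuration. If $\sys_d(m_1,\dots,m_r)$ is nonempty, then for any
field $F\supset\C$ and any distinct points of $F^2$ there is a nonzero
polynomial over $F$, of degree at most $d$, with at least these multiplicities.
\end{remark}

\begin{definition}
For $L=\sys_D(m_1,\dots,m_r)$ put
$$\edim L:=\max\Big\{\#D-1-\sum_{i=1}^r\binom{m_i+1}2,\,-1\Big\}.$$
The system is \textit{special} if $\dim L>\edim L$, and \textit{non-special}
if the two numbers agree.
\end{definition}

\section{The Hirschowitz--Harbourne Conjecture}

Let $X_r$ be the blow-up of $\proj^2$ at $r$ very general points, $H$ the class
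of a line, and $E_1,\dots,E_r$ the exceptional curves.

\begin{conjecture}[Hirschowitz--Harbourne]\label{hh}
A nonempty system $\sys_d(m_1,\dots,m_r)$ is special if and only if
$(dH-\sum m_iE_i).C\leq-2$ for some smooth rational curve $C\subset X_r$ with
$C^2=-1$.
\end{conjecture}

Dumnicki and Jarnicki \cite{DJ} proved this for $m_i\leq11$, and Dumnicki
\cite{Dum} for equal multiplicities up to $42$. For unbounded multiplicities
its best known consequence is Nagata's inequality $d\sqrt r>\sum m_i$,
$r\geq10$. This was recently proved by OpenAI \cite{O1}; see also
\cite{O2,Tev,Bru,Ito,LU}. Nagata's inequality sees only the mean of the
multiplicities, and gives one nef ray of square zero on each $X_r$. Biran's
substitution \cite{Bir} produces countably many more from it. Other nef rays of
square zero were found in \cite{CHMR,CMR,LU2}.

Our main result allows any number of values, in arbitrary real proportions. Its
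proof is completed in Section~\ref{secrep}.

\begin{theorem}\label{main}
Let $I_1,\dots,I_s$ be a partition of $\{1,\dots,r\}$ with $\#I_j\geq16$ for
all $j$.
\begin{enumerate}
\item If the real numbers $\mu_1,\dots,\mu_r\geq0$ are constant on each $I_j$,
then the class
$$\Big(\sum\mu_i^2\Big)^{1/2}H-\sum\mu_iE_i$$
is nef on $X_r$.
\item For arbitrary $m_1,\dots,m_r\in\N$, if $\sys_d(m_1,\dots,m_r)$ is
nonempty, then
$$d^2\geq\sum_{j=1}^s\frac1{\#I_j}\Big(\sum_{i\in I_j}m_i\Big)^2 .$$
\end{enumerate}
\end{theorem}

Part (1) determines the nef cone of $X_r$ on the whole subspace of classes
which are constant on the $I_j$. There a class $\delta H-\sum\mu_iE_i$ is nef
if and only if $\delta$, the $\mu_i$ and its square are nonnegative.

This falls short of Conjecture~\ref{hh} in three ways. We need repeated
multiplicities. The conjecture predicts that $16$ can be lowered to $9$. Even
for repeated multiplicities, an interval of degrees of length at most
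$\sqrt r-3$ remains undecided (Theorem~\ref{reg}).

\section{Reduction method}

We reduce polygons instead of diagrams. The operations of this section are
known. Cutting is due to Dumnicki \cite{Dum}. The use of compression, real
shears and a nodal curve comes from \cite{O1,O2}, and for the nodal curve we
follow \cite[Proposition 1.8]{LU}. We include the short proofs in the form
needed here.

\begin{definition}
A \textit{list} is a finite nonempty sequence $\mu=(\mu_1,\dots,\mu_r)$ of
positive reals. Its \textit{volume} is $\vol\mu:=\sum\mu_i^2$. The list
\textit{exhausts} a convex polygon $\Delta\subset\R^2$ if
$\sys_D(m_1,\dots,m_r)$ is empty whenever, for some $\kappa>0$, the set $D$
lies in a translate of $\kappa\Delta$ and $m_i>\kappa\mu_i$ for all $i$. We
write $\Delta\to\Delta'$ if every list exhausting $\Delta'$ also exhausts
$\Delta$.
\end{definition}

For $a,b,c,\ell>0$ and $s\in\R$ put
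$$T(a,b):=\conv\{(0,0),(a,0),(0,b)\},\qquad
S(c,\ell,s):=\conv\{(0,0),(\ell,0),(s,c)\}.$$
The one-term list $(a)$ exhausts $T(a,a)$, since the multiplicity of a
polynomial at a point does not exceed its degree.

\begin{remark}\label{pert}
Exhaustion is unaffected by translations, by $GL_2(\Z)$, and by scaling $\mu$
and $\Delta$ together. In particular, in $S(c,\ell,s)$ only $s$ modulo $c$
matters. If $\mu$ exhausts $\Delta$, then $(1+\epsilon)\mu$ exhausts every
polygon sufficiently close to $\Delta$. If $(1+\epsilon)\mu$ exhausts a fixed
polygon for all $\epsilon>0$, then so does $\mu$. Hence in the proofs below we
may perturb $\ell$ and $s$ slightly.
\end{remark}

\begin{proposition}\label{cut}
Let a line divide $\Delta$ into polygons $\Delta_1$, $\Delta_2$, exhausted by
$\mu$, $\nu$ respectively. Then the concatenation $(\mu,\nu)$ exhausts
$\Delta$.
\end{proposition}

\begin{proof}
Split $D=D_1\cup D_2$ accordingly, assigning the points on the line to $D_1$.
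There is an affine function $\lambda(i,j)=\lambda_0+\lambda_1i+\lambda_2j$
which is negative on $D_1$ and positive on $D_2$. Start from general points.
For $t>0$ multiply those belonging to $\mu$ by
$(t^{\lambda_1},t^{\lambda_2})$, and those belonging to $\nu$ by its inverse.
Up to rescaling of rows, the column of $\beta\in D$ is multiplied by
$t^{\lambda(\beta)}$ in the first group of rows and by $t^{-\lambda(\beta)}$ in
the second. Multiply this column by $t^{|\lambda(\beta)|}$ and let $t\to0$. The
limit is block diagonal, and both blocks have independent columns.
\end{proof}

\begin{proposition}\label{compress}
Let $h(y)$ be the length of the horizontal chord of $\Delta$ at height $y$,
for $y$ in the projection of $\Delta$. Then
$\Delta\to\{(x,y)\mid0\leq x\leq h(y)\}$, and similarly for vertical chords.
In particular
\begin{align}
S(c,\ell,s)&\to T(\ell,c)&&\text{for all }s,\label{low}\\
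S(c,\ell,s)&\to T(s,c\ell/s)&&\text{for }s\geq\ell.\label{wide}
\end{align}
\end{proposition}

\begin{proof}
Suppose that row $j$ of $D$ has $n_j$ elements. By the Vandermonde determinant,
the span of the corresponding powers of $X$ has a basis with orders
$0,\dots,n_j-1$ at $X=1$. Substitute $X=1+t\xi$, normalize, and let $t\to0$. A
basis of $V_D$ then tends to the monomials $\xi^iY^j$, $0\leq i<n_j$. So if the
system on these monomials is empty, then the system on $D$ is empty. As $n_j-1$
is at most the length of the chord containing row $j$, the first claim follows.

Horizontal compression gives \eqref{low}. For $s\geq\ell$ vertical compression
turns $S(c,\ell,s)$ into $S(c\ell/s,s,\ell)$, and \eqref{low} then gives
\eqref{wide}.
\end{proof}

\begin{proposition}\label{node}
Let $c=\min\{a/3,b/2\}$. Then $T(a,b)\to S(c,ab/c,s)$ for every $s\in\R$.
\end{proposition}

\begin{proof}
Put $\ell=ab/c=\max\{2a,3b\}$, so that $\ell\geq6c$. By Remark~\ref{pert} we
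may assume that $0<s<c$ and that $s/(\ell-s)$ is irrational. After an integral
translation, $D\subset\kappa T(a,b)$.

Take holomorphic coordinates $\xi,\eta$ at the origin in which
$g=Y^2-X^2(1+X)$ equals $\xi\eta$. Give them weights $1/s$ and $1/(\ell-s)$.
Each nonzero $f\in V_D$ has a unique term of least weight. Let $D'$ be the set
of exponents of these terms. Choose a basis of $V_D$ with distinct least terms
and rescale $\xi,\eta$ according to the weights. The normalized basis tends,
uniformly on compact sets, to the monomials with exponents in $D'$. So
emptiness of a system on $D'$ implies emptiness on $D$.

To locate $D'$, give $X,Y$ degrees $1/a,1/b$. Then $\deg g=1/c$. Write
$f=g^jf_0$ with $g\nmid f_0$, so that $\deg f_0\leq\sigma:=\kappa-j/c$. The
polynomial $f_0(u^2-1,u^3-u)$ is nonzero, of degree at most $\ell\sigma$ in
$u$. Its orders $\alpha,\beta$ at $u=\pm1$ are the orders of $f_0$ on the two
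branches of $g=0$. Hence, with suitable labelling, $\xi^\alpha$ and
$\eta^\beta$ occur in $f_0$. Since $\alpha+\beta\leq\ell\sigma$, one of them
has weight at most $\sigma$. The least exponent of $f$ thus lies in
$(j,j)+\sigma T(s,\ell-s)$, and
$$D'\subset\kappa Q,\qquad Q:=\conv\{(0,0),(s,0),(c,c),(0,\ell-s)\}.$$
As $s<c$, the polygon $Q$ is a quadrilateral with a diagonal from $(0,0)$ to
$(c,c)$. Apply $(x,y)\mapsto(s-x+y,y)$ and compress vertically. The result is
$S(c,\ell,s)$.
\end{proof}

\section{Reduction along a quartic}

Proposition~\ref{node} provides one free shear $s$, which by \eqref{wide} can
be adjusted to one value of the multiplicities. A quartic provides three
independent shears, on triangles of arbitrary areas. The first step of the
proof is the degeneration to a cone, used for cubics in \cite{O1,Tev}.
Inequality \eqref{slope} is the usual specialization of divisors to a dual
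graph, as in \cite{Bak}.

\begin{theorem}\label{quartic}
Let $1\leq n\leq3$, let $\ell_1,\dots,\ell_n>0$ have sum $4$, and let
$s_1,\dots,s_n\in\R$. If $\mu^{(j)}$ exhausts $S(\frac14,\ell_j,s_j)$ for each
$j$, then $(\mu^{(1)},\dots,\mu^{(n)})$ exhausts $T(1,1)$.
\end{theorem}

\begin{proof}
By Remark~\ref{pert} we may take $\ell_j,s_j$ rational and $0<s_j\leq\frac14$.
For $n<j\leq4$ put $\ell_j=0$, and choose rational $s_j>0$ so that
$s_1+\dots+s_4=2$.

Write the concatenated list as $(\mu_1,\dots,\mu_r)$ and suppose that the claim
fails. Then some system $\sys_d(m_1,\dots,m_r)$ with $d\geq1$ and
$m_t>d\mu_t$ is nonempty. For $j\leq n$ let
$$D_j:=\{(k,i)\in\Z^2\mid 0\leq4i\leq d,\ \
-(d-4i)s_j\leq k\leq(d-4i)(\ell_j-s_j)\}.$$
This set lies in a translate of $d\,S(\frac14,\ell_j,s_j)$. So we can fix
points $(x_t,y_t)\in(\C^*)^2$, with distinct $x_t$, such that for each
$j\leq n$:
\begin{itemize}
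\item[$(*)$] no nonzero element of $V_{D_j}$ has multiplicity at least $m_t$ at
$(x_t,y_t)$ for all indices $t$ belonging to $\mu^{(j)}$.
\end{itemize}

\textit{Step 1. The quartic.}
Choose positive integers $a_j,b_j$, $j=1,\dots,4$, such that $a_js_j\in\Z$ and
\begin{equation}\label{close}
a_js_j+b_j(s_j-\ell_j)\quad\text{does not depend on }j.
\end{equation}
For instance, take $b_j=N$ and $a_j=N(2+\ell_j-s_j)/s_j$ with $N$ sufficiently
divisible. Put $k_j=a_j+b_j$.

Let $Q_1,Q_2$ be smooth conics meeting transversally at
$q_1,\dots,q_4\in\C^2$. Let $P_j$ be a conic containing all of these points
except $q_j$. Consider
$$G=Q_1Q_2-\sum_{j=1}^4\tau^{k_j}P_j^2$$
over $\C[[\tau]]$. Near $q_j$ we have $G=G_0-\tau^{k_j}P_j^2$. Here $P_j$ is a
unit, and $G_0$ lies in $(Q_1,Q_2)^2$ and is congruent to $Q_1Q_2$ modulo
$\tau$. By the Morse lemma with a parameter, the surface $G=0$ has formal
equation $\xi\eta=\tau^{k_j}$ at $q_j$. Elsewhere it is regular.

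Let $\mathcal B$ be the minimal resolution of this projective family. Its
generic fibre $B$ is a smooth quartic over $F=\C((\tau))$. Its special fibre is
reduced and nodal, with smooth rational components. The dual graph consists of
$Q_1$, $Q_2$ and four paths joining them, the $j$-th having $k_j$ edges. Let
$C_j$ be the vertex of the $j$-th path at distance $a_j$ from $Q_1$ along it.
Let $C_j^-$, $C_j^+$ be its neighbours towards $Q_1$, $Q_2$. Fix a coordinate
$x$ on $C_j$ with value $0$ on $C_j^-$ and $\infty$ on $C_j^+$.

For a function $u$ on the vertices put
$$\nabla u(C):=\sum_{C'\text{ adjacent to }C}\big(u(C')-u(C)\big).$$
Define $\psi$ by $\psi(Q_1)=0$ and by its increments along the $j$-th path:
they equal $s_j$ up to $C_j$, and $s_j-\ell_j$ afterwards. This is consistent
by \eqref{close}, and $\psi(C_j)\in\Z$. We have
$$\nabla\psi(Q_1)=\nabla\psi(Q_2)=2,\qquad\nabla\psi(C_j)=-\ell_j,$$
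and $\nabla\psi=0$ elsewhere. Thus $\nabla\psi(C)=\deg\mathcal O(1)|_C$ for
$C\neq C_1,\dots,C_n$.

\textit{Step 2. The cone.}
For $t$ belonging to $\mu^{(j)}$ choose a section of $\mathcal B$ through the
point $x=x_t$ of $C_j$. It gives a point $p_t\in B(F)$ in the affine plane. Put
$z_t=\tau^{4\psi(C_j)}y_t$. We claim that there is a nonzero
$$\Phi=\sum_{0\leq4i\leq d}f_iz^i,\qquad f_i\in H^0(B,\mathcal O(d-4i)),$$
with multiplicity at least $m_t$ at $(p_t,z_t)\in B\times\mathbb A^1$ for all
$t$. Here sections are regarded as functions on the affine part of $B$.

Indeed, the family $G=\varepsilon z$ in $\mathbb A^3$ is smooth over
$F[[\varepsilon]]$. Its special fibre is the affine part of
$B\times\mathbb A^1$, and its generic fibre is the affine plane. Lift the
points $(p_t,z_t)$ to sections. By Remark~\ref{open}, a nonzero polynomial of
degree at most $d$ over $F((\varepsilon))$ has the required multiplicities at
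the lifted points. Expand it as
$$\sum g_iG^i=\sum\varepsilon^ig_iz^i,$$
where $g_i$ lies in a fixed complement, defined over $F$, to the multiples of
$G$ among polynomials of degree at most $d-4i$. Multiply by the power of
$\varepsilon$ which makes all $\varepsilon^ig_i$ integral and not all divisible
by $\varepsilon$, and put $\varepsilon=0$. Multiplicities do not drop under
specialization, so the claim follows.

\textit{Step 3. A minimum principle.}
Let $0\neq f\in H^0(B,\mathcal O(e))$, and let $\varphi_f(C)$ be its order
along a component $C$. Then $\bar f_C:=(\tau^{-\varphi_f(C)}f)|_C$ is a nonzero
rational section of $\mathcal O(e)|_C$, regular away from the nodes.

At a node $C\cap C'$ write $\tau=\xi\eta$, with $C=\{\xi=0\}$. There
$f=\xi^{\varphi_f(C)}\eta^{\varphi_f(C')}h$ with $h$ regular. So
\begin{equation}\label{slope}
\operatorname{ord}_{C\cap C'}\bar f_C\geq\varphi_f(C')-\varphi_f(C).
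\end{equation}
Summing over $C'$ gives $\nabla\varphi_f(C)\leq e\deg\mathcal O(1)|_C$.

Therefore $u=\varphi_f-e\psi$ satisfies $\nabla u\leq0$ at every vertex other
than $C_1,\dots,C_n$. If $u$ attains its minimum at such a vertex, it also
attains it at all neighbours. The graph is connected, so the minimum is
attained at one of $C_1,\dots,C_n$.

\textit{Step 4. The limit.}
For $f_i\neq0$ put $u_i=\varphi_{f_i}-(d-4i)\psi$. Let $M$ be the least value
taken by any $u_i$ at any vertex. By Step 3 there is $j\leq n$ for which
$$J:=\{i\mid u_i(C_j)=M\}\neq\varnothing.$$
Substitute $z=\tau^{4\psi(C_j)}y$ in $\Phi$. The coefficient of $y^i$ then has
order $u_i(C_j)+d\psi(C_j)$ along $C_j$. Divide by $\tau^{M+d\psi(C_j)}$ and
restrict to $C_j\times\mathbb A^1$. We obtain a nonzero Laurent polynomial
$$\bar\Phi(x,y)=\sum_{i\in J}\bar f_{i,C_j}(x)\,y^i .$$
It has multiplicity at least $m_t$ at $(x_t,y_t)$ for every $t$ belonging to
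$\mu^{(j)}$.

For $i\in J$ we have $u_i(C_j^\pm)\geq u_i(C_j)$. By \eqref{slope}, the order
of $\bar f_{i,C_j}$ is at least $-(d-4i)s_j$ at $x=0$, and at least
$(d-4i)(s_j-\ell_j)$ at $x=\infty$. Hence $\bar\Phi\in V_{D_j}$, contrary to
$(*)$.
\end{proof}

\section{Systems with repeated multiplicities}\label{secrep}

Three shears suffice for any number of values. Groups of comparable volume can
be merged, and the groups too small to be merged can share one shear.

\begin{definition}
A \textit{block} is a list $(w^{\times k})$ of $k\geq16$ equal numbers. A list
of volume $v$ is \textit{round} if it exhausts $T(\sqrt v,\sqrt v)$. It is
\textit{flexible} if it exhausts $T(a,b)$ whenever $ab=v$ and
$\frac14\leq a/b\leq4$.
\end{definition}

\begin{proposition}\label{blocks}
\begin{enumerate}
\item If $w\leq c$, then $(w^{\times k})$ exhausts $S(c,kw^2/c,kw)$.
\item Every block is flexible.
\item If $\mu,\nu$ are flexible and $\frac13\leq\vol\mu/\vol\nu\leq3$, then
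$(\mu,\nu)$ is flexible.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) As $kw\geq kw^2/c$, the triangle reduces to $T(kw,w)$ by \eqref{wide}.
Lines through $(0,w)$ cut the latter into $k$ triangles of base $w$ and height
$w$. Each of them reduces to $T(w,w)$ by \eqref{low}. Apply
Proposition~\ref{cut}.

(2) Let $ab=kw^2$ and $b\leq a\leq4b$. Since $k\geq16$, we have $a\geq4w$ and
$b\geq2w$. So $\min\{a/3,b/2\}\geq w$, and we combine Proposition~\ref{node}
with (1).

(3) Let $ab=\vol\mu+\vol\nu$ and $b\leq a\leq4b$. Put $\theta=\vol\mu/(ab)$, so
that $\frac14\leq\theta\leq\frac34$. A line through $(0,b)$ cuts $T(a,b)$ into
triangles which reduce to $T(\theta a,b)$ and $T((1-\theta)a,b)$. In both, the
ratio of the legs lies in $[\frac14,3]$.
\end{proof}

\begin{proposition}\label{tent}
Let $c>0$ and let $\mu$ consist of blocks of volume at most $4c^2$ each. Assume
that every concatenation of some of these blocks with volume at most $c^2$ is
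round. Then $\mu$ exhausts $S(c,\vol\mu/c,s)$ for some $s$.
\end{proposition}

\begin{proof}
Call a list small if its volume is less than $c^2/4$. Start with the blocks. As
long as there are two small lists whose volumes differ by a factor of at most
$3$, concatenate them. By Proposition~\ref{blocks} all lists stay flexible, and
their volumes stay at most $4c^2$.

At the end the volumes of the small lists decrease by factors greater than $3$.
So their concatenation $\nu$ has volume
$$v<\frac{c^2}4\Big(1+\frac13+\frac19+\dots\Big)<c^2,$$
and $\nu$ is round. Put $s=\sqrt v$. (If no small list is left, take any $s$
and omit $\nu$.)

Cut $S(c,\vol\mu/c,s)$ by lines through $(s,c)$. Let the first piece have base
$v/c$, and let each remaining list $\lambda$ receive a piece of base
$\vol\lambda/c$. Since $s\geq v/c$, the first piece reduces to
$T(\sqrt v,\sqrt v)$ by \eqref{wide}, so $\nu$ exhausts it. The piece of
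$\lambda$ reduces to $T(\vol\lambda/c,c)$ by \eqref{low}. Here
$\frac14\leq\vol\lambda/c^2\leq4$, so $\lambda$ exhausts it.
Proposition~\ref{cut} finishes the proof.
\end{proof}

\begin{theorem}\label{round}
Every concatenation of blocks is round.
\end{theorem}

\begin{proof}
We use induction on the number of blocks. Scale the total volume to $1$, and
let $v_1\geq v_2\geq\dots$ be the volumes of the blocks. For $c<1$, a
concatenation of some of the blocks with volume at most $c^2$ omits at least
one block. So it is round by induction, as Proposition~\ref{tent} requires.
Call a block large if its volume exceeds $\frac14$. There are at most three
large blocks.

\textit{Case 1. There are at most two large blocks.}
Divide the list into at most three parts: each large block forms a part, and
the other blocks, if any, together form one more. For a part of volume $v$ put
$\ell=4v$. These numbers add up to $4$.

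A large block $(w^{\times k})$ has $16w^2\leq1$. By
Proposition~\ref{blocks}(1) it exhausts $S(\frac14,\ell,s)$ for some $s$. The
same holds for the remaining part, by Proposition~\ref{tent} with $c=\frac14$.
Apply Theorem~\ref{quartic}.

\textit{Case 2. There are three large blocks.}
Put $b=1-v_1$. A line through a vertex cuts $T(1,1)$ into triangles which
reduce to $T(1,v_1)$ and $T(1,b)$. The first block is flexible and
$v_1>\frac14$, so it exhausts $T(1,v_1)$.

Put $c=\min\{\frac13,\frac b2\}$. Since $v_3>\frac14$, we have
$$v_2<b-\tfrac14\leq b^2,\qquad v_2\leq\tfrac12(1-v_3)<\tfrac38<\tfrac49.$$
Hence $v_2\leq4c^2$. By Proposition~\ref{tent}, the blocks other than the first
together exhaust $S(c,b/c,s)$ for some $s$. By Proposition~\ref{node} they
exhaust $T(1,b)$. Apply Proposition~\ref{cut}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
(1) The nef cone is closed, so we may assume that all $\mu_i>0$. Let
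$\delta=\sqrt{\vol\mu}$ and $A=\delta H-\sum\mu_iE_i$, so that $A^2=0$. Suppose
that $A.C<0$ for a curve $C$. For small $\epsilon>0$ the class $A-\epsilon C$
has positive square and positive degree. Hence it is big, and so is $A$.

The big cone is open. It therefore contains a rational class
$\delta'H-\sum\mu_i'E_i$ with $0<\delta'<\delta$ and $\mu_i'>\mu_i$. A multiple
of this class is effective. We get a nonempty system $\sys_d(m_1,\dots,m_r)$
with $m_i>(d/\delta)\mu_i$. This contradicts Theorem~\ref{round}, by which
$\mu$ exhausts $T(\delta,\delta)$.

(2) For $i\in I_j$ let $\mu_i$ be the mean of the multiplicities over $I_j$.
Then $\sum\mu_im_i=\sum\mu_i^2$, and this number $v$ is the right-hand side of
the required inequality. Intersecting the effective class $dH-\sum m_iE_i$ with
the nef class from (1) gives $d\sqrt v\geq v$.
\end{proof}

\section{Bounding the regularity}

As in \cite{DJ}, let $\rg(m_1,\dots,m_r)$ be the least $d$ for which
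$\sys_d(m_1,\dots,m_r)$ is both nonempty and non-special.

\begin{theorem}\label{reg}
Suppose that each value occurs at least $16$ times among $m_1,\dots,m_r$. Put
$$d_-=\Big(\sum m_i^2\Big)^{1/2},\qquad
d_+=\Big(\sum(m_i+1)^2\Big)^{1/2}-3.$$
Then $\sys_d(m_1,\dots,m_r)$ is empty for $d<d_-$, and is nonempty and
non-special for $d>d_+$. Moreover $d_+-d_-\leq\sqrt r-3$. In particular
$$\lceil d_-\rceil\leq\rg(m_1,\dots,m_r)\leq\lfloor d_+\rfloor+1.$$
\end{theorem}

\begin{proof}
Emptiness is Theorem~\ref{main}(2), and the bound on $d_+-d_-$ is the triangle
inequality. Let $d>d_+$ and $L=dH-\sum m_iE_i$. By Theorem~\ref{main}(1), the
class
$$L-K_{X_r}=(d+3)H-\sum(m_i+1)E_i$$
is nef and big. By the Kawamata--Viehweg theorem
\cite[Theorem 4.3.1]{Laz}, $L$ has no higher cohomology. It remains to see that
$\chi(L)>0$.

Put $w_i=m_i+\frac12$. The largest entry of $w$ occurs at least $16$ times, so
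$$\|w\|^2\leq\max w_i\cdot\sum w_i\leq\tfrac1{16}\Big(\sum w_i\Big)^2.$$
Therefore
$$(d+3)^2>\|w\|^2+\sum w_i+\tfrac r4\geq(\|w\|+2)^2 .$$
It follows that $2\chi(L)=(d+\frac32)^2-\|w\|^2+\frac{r-1}4>0$.
\end{proof}

\begin{example}
Take the multiplicities $(100^{\times16},30^{\times16},1^{\times16})$. Nagata's
inequality, applied to any subset of at least ten of the points, excludes no
degree above $400$. Theorem~\ref{reg} shows that the system is empty for
$d\leq417$, and nonempty and non-special for $d\geq420$.
Conjecture~\ref{hh} predicts regularity $419$.
\end{example}

\section{A system without a reduction algorithm}

The proofs above use changes of coordinates as well as removal of monomials.
Dumnicki and Jarnicki conjectured that removal alone always detects
non-speciality. In \cite{DJ}, a \textit{reduction algorithm} for
$L=\sys_D(m_1,\dots,m_r)$, with $D\subset\N^2$ any finite set, is a chain
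$D=D_r\supset\dots\supset D_0$ with $\#D_0-1\leq\edim L$ whose differences
$R_j=D_j\setminus D_{j-1}$ satisfy the following conditions.
\begin{enumerate}
\item[(a)] $\#R_j\leq\binom{m_j+1}2$, and $\sys_{R_j}(m_j)$ is non-special.
\item[(b)] $\sys_P(m_j)$ is special for every other subset $P\subset D_j$ with
the same cardinality and the same sum of elements as $R_j$.
\end{enumerate}
Their conjecture asserts that each non-special system has such a chain.

\begin{theorem}
Let
$$D=\big(\{3,4,18,19\}\times\{0\}\big)\cup\big(\{2,3,\dots,17\}\times\{1\}\big)
\cup\big(\{0,1,15,16\}\times\{2\}\big).$$
The system $\sys_D(2^{\times8})$ is non-special and admits no reduction
algorithm.
\end{theorem}

\begin{proof}
As $\#D=24$, the expected dimension is $-1$. Let $f=f_0+f_1Y+f_2Y^2\in V_D$ be
singular at eight points $(x_i,1)$ with distinct $x_i>0$. Then $f_2-f_0$
vanishes at every $x_i$. It has at most eight terms, so it is zero by
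Descartes' rule of signs. The supports of $f_0$ and $f_2$ are disjoint, hence
$f_0=f_2=0$. Now $f_1/X^2$ has degree at most $15$ and eight double roots, so
$f=0$. Thus the system is empty.

Suppose that a reduction algorithm exists. Then $D_0=\varnothing$ and every
$R_j$ has three elements. For a three-element set $P$, the system $\sys_P(2)$
is non-special exactly when $P$ is not collinear. The middle row has $16$
points, so each $R_j$ contains exactly two of them. Write
$$R_8=\{(a,1),(b,1),(c,y)\},\qquad y\in\{0,2\},\qquad\sigma=a+b\in[5,33].$$
We find another non-collinear triple in $D$ with the same sum, contradicting
(b).

If $7\leq\sigma\leq31$, use another pair in the middle row with sum $\sigma$.
The symmetry $(i,j)\mapsto(19-i,2-j)$ of $D$ reduces the remaining cases to
$\sigma\in\{5,6\}$. Let $c_0$ be the least abscissa in row $y$.
\begin{itemize}
\item If $c\neq c_0$, take $(c_0,y)$ and a pair in the middle row with sum
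$\sigma+c-c_0\leq22$.
\item If $c=c_0$ and $\sigma=6$, take $(c+1,y),(2,1),(3,1)$.
\item If $c=c_0$ and $\sigma=5$, take $(c,y),(1,2),(4,0)$.\qedhere
\end{itemize}
\end{proof}

\begin{remark}
This set $D$ is not a diagram in the sense of \cite{DJ}. The example leaves
open whether the non-special systems $\sys_d(m_1,\dots,m_r)$ admit reduction
algorithms.
\end{remark}

\end{document}
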